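# Fatou Components of Volume-Preserving Surface Automorphisms

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Let $f$ be an automorphism of a compact Kähler surface $X$, with positive entropy $\log\lambda$. Its Fatou set is the largest open set on which the forward iterates are normal. A Fatou component is a *rotation domain* if some sequence $f^{n_j}$, $n_j\to\infty$, converges on it to the identity. The limits of the iterates then contain a real torus, whose dimension is the *rank* of the domain.

Rotation domains occur on non-projective K3 surfaces [M1], on rational surfaces [M2, BK1], and on projective K3 surfaces [Cao]. Bedford and Kim [BK3] found a family of maps with a rotation domain containing compact curves, and they linearized this domain globally. In general, the two-sided Fatou set is hyperbolic modulo periodic curves, and its recurrent components are rotation domains (see [DS, Mo, CD]). In dimension two, however, Fatou components can wander [ABDPR, BB].

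All the automorphisms just mentioned with rotation domains have a nonzero meromorphic section $\eta$ of some $K_X^{\otimes m}$, $m\ge1$, such that
$$f^*\eta=\delta\eta,\qquad \delta\in{\bf C}^*.\tag{0.1}$$
Such a form exists whenever $X$ is not rational, and whenever $X$ has a pluri-anticanonical curve. If $|\delta|=1$, then $f$ preserves the measure ${\rm vol}=|\eta|^{2/m}$. Fatou components of finite volume are then rotation domains [BK3, §1].

On a rational surface the total volume is often infinite, and Poincaré's recurrence theorem does not apply. For birational maps recurrence does fail: an area-preserving Hénon map sends an open set to the pole of $dx\wedge dy$. Our first result is that this never happens for automorphisms.

**Theorem A.** *If (0.1) holds with $|\delta|=1$, then almost every point of $X$ is recurrent, and every Fatou component is a rotation domain. In particular, $f$ has no wandering component and no parabolic basin.*

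This applies, for instance, to the maps of [Bl], and to the families of [BK2], which have iterates tangent to the identity along curves.

Let $E$ be the union of the periodic curves, and let $\pi:X\to Y$ be its contraction. The next theorem shows that the large rotation domain of [BK3] is forced by the number $\delta$ alone.

**Theorem B.** *Suppose that (0.1) holds for a 2-form $\eta$ which has a pole. Then the poles lie in a single connected component $D$ of $E$, and $\delta$ is a root of unity or a Galois conjugate of $\lambda$.*

1. *If $\delta$ is a root of unity, then $D$ is disjoint from the Fatou set.*
2. *If $|\delta|=1$ and $\delta$ is not a root of unity, then all of $D$ lies in a rotation domain of rank 1.*
3. *If $|\delta|\ne1$, then $\pi(D)$ is attracting for $f$ or $f^{-1}$. Its basin has full measure and is biholomorphic to a weighted cone.*

A *weighted cone* is a normal affine surface in ${\bf C}^n$ invariant under an action $\tau\cdot z=(\tau^{w_1}z_1,\dots,\tau^{w_n}z_n)$ with all $w_i>0$.

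No assumption is made on the polar divisor. For a reduced cubic the assertion about $\delta$ goes back to [M2], and rank 1 domains at the singular point of the cubic were found in [BK1]. For the maps of [BK3], part 2 shows that the second-level fibers ${\cal F}^2_s$ lie in the rotation domain, which was left undecided there.

Finally, we linearize all rotation domains globally. This needs neither an invariant form nor a fixed point.

**Theorem C.** *Let $U$ be a rotation domain of an automorphism of positive entropy. Then $U$ contains every periodic curve that it meets. The set $W=\pi(U)$ is open, and with its torus action it has one of the following forms.*

- (I) *The rank is 2, and $W$ is a logarithmically convex Reinhardt domain in $({\bf C}^*)^2$, ${\bf C}\times{\bf C}^*$, or ${\bf C}^2/\Gamma$ with $\Gamma$ finite cyclic. In the last case it contains the origin.*
- (II) *The rank is 1, and $W$ is a pseudoconvex neighborhood of the vertex of a weighted cone, with $\tau\cdot W\subset W$ for $0<|\tau|\le1$.*
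- (III) *The rank is 1. After removal of an invariant, possibly empty, analytic curve, $W$ is a domain in $\Sigma\times{\bf C}^*$, where $\Sigma$ is an open Riemann surface and the circle rotates the second factor.*

*In cases (I) and (II), $U$ itself embeds equivariantly in a resolution of the model surface.*

Together, Theorems A and C describe the Fatou components of every automorphism satisfying (0.1) with $|\delta|=1$. We know no example of type (III), and we do not exclude it. We also do not describe the Fatou set when $|\delta|<1$.

In §1 we study rotation near a periodic curve, and in §2 the geometry of the poles. The last two parts of Theorem B are proved in §3. Theorem A and the first part of Theorem B are proved in §4, and Theorem C in §5.

## §1. Periodic curves

We use the following standard facts (see [C]).

- The surface $X$ is rational, or is a blowup of a torus, a K3 surface or an Enriques surface.
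- Each eigenvalue of $f^*$ on $H^2(X,{\bf C})$ is a root of unity or a Galois conjugate of $\lambda$.
- There are closed positive currents $T^\pm$, with continuous potentials, such that $f^*T^\pm=\lambda^{\pm1}T^\pm$. The class $\theta$ of $T=T^++T^-$ is nef, and $\theta^2>0$.
- The irreducible curves $C$ with $\theta\cdot C=0$ are exactly the periodic ones. They are finite in number, and their intersection matrix is negative definite.
- There are infinitely many saddle periodic points.

By Grauert's criterion, $E$ contracts to finitely many points of a normal surface $Y$. We write $f$ also for the induced automorphism of $Y$. By normality, holomorphic functions on $X-E$ are constant. Only finitely many saddles lie on $E$, since an automorphism of infinite order of a smooth curve has at most two periodic points.

Choose an $f$-invariant effective divisor $F$ with support $E$ such that $-F$ is $\pi$-ample. After replacing $F$ by a multiple, $\pi$ is the blowup of the invariant ideal ${\cal I}=\pi_*{\cal O}(-F)$.

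**Lemma 1.1.** *Let $W\subset Y$ be open. Suppose that the powers of an iterate of $f$ are dense in a compact group ${\cal G}\subset{\rm Aut}(W)$. Then ${\cal G}$ acts continuously on $\pi^{-1}W$. In particular, $\pi^{-1}W$ lies in the Fatou set.*

*Proof.* Ideals are closed under locally uniform limits, so ${\cal G}$ preserves ${\cal I}$ and lifts to its blowup. Let $\varphi_i$ be local generators of ${\cal I}$. By the open mapping theorem we can write $\varphi_i\circ g=\sum_j a_{ij}(g)\varphi_j$, where the matrix of functions $(a_{ij}(g))$ tends to the identity as $g\to{\rm id}$. This gives continuity. ∎

The next lemma is in the spirit of Gabrielov's convergence theorem [G]. Let $D$ be a connected component of $E$, let $y=\pi(D)$, and let $\varphi_j\in{\cal O}_{Y,y}$ be a sequence of germs. Call $x\in D$ *good* if the germs of the $\varphi_j\circ\pi$ at $x$ extend to a common neighborhood of $x$ and are uniformly bounded there.

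**Lemma 1.2.** *If one point of $D$ is good, then the $\varphi_j$ extend to a common neighborhood of $y$ and are uniformly bounded there.*

*Proof.* After blowing up, we may assume that $D$ has simple normal crossings. The good set is open and $D$ is connected. So it suffices to show that a component $C$ which has a good point consists of good points.

Since $\pi$ is the blowup of an ideal, there are meromorphic functions near $D$ which are local coordinates at a point of $C$. Hence there is a meromorphic vector field $\xi$ near $C$ which is holomorphic and transverse to $C$ at all points of $C$ outside a finite set $Q$. For $p\in C-Q$ and small $\tau$,
$$\varphi_j\circ\pi(\exp(\tau\xi)p)=\sum_k c_{j,k}(p)\tau^k,\qquad c_{j,k}=\frac{\xi^k(\varphi_j\circ\pi)}{k!}\Big|_C .$$
The function $c_{j,k}$ is meromorphic on $C$. Its poles lie in $Q$ and have order at most $bk$, where $b$ depends only on $\xi$.

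On a small closed disk $B\subset C-Q$ of good points, the Cauchy estimates give $|c_{j,k}|\le K^{k+1}$. If $g_q$ is the Green function of $C-B$ with pole $q$, the maximum principle gives
$$\log|c_{j,k}|\le(k+1)\log K+bk\sum_{q\in Q}g_q\quad\text{on }C-B.$$
Thus every point of $C-Q$ is good.

At $q\in Q$ take coordinates $(u,v)$ with $C=\{v=0\}$, and write $\varphi_j\circ\pi=\sum a_{j,k}(u)v^k$. On a small circle $|u|=\epsilon$ we have $|a_{j,k}|\le K_1^{k+1}$. The same bound holds inside the circle, so $q$ is good. ∎

**Proposition 1.3.** *Let $U$ be a rotation domain, with $f^{n_j}\to{\rm id}$ on $U$. Then $T=0$ on $U$. If $U$ meets a connected component $D$ of $E$, then $f^{n_j}\to{\rm id}$ near $y=\pi(D)$ in $Y$, and $T=0$ near $D$.*

*Proof.* On any open set where $f^{n_j}\to{\rm id}$, continuity of the potentials gives $\lambda^{\pm n_j}T^\pm\to T^\pm$. So $T^\pm=0$ there.

Suppose that $U$ meets $D$. Then $f^{n_j}(y)=y$ for large $j$. Let $z$ be a local embedding of $(Y,y)$ in $({\bf C}^n,0)$. The points of $U\cap D$ are good for the germs $z_i\circ f^{n_j}$. By Lemma 1.2 and Vitali's theorem, these germs extend to a fixed connected neighborhood of $y$ and converge there to $z_i$.

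On a smaller connected neighborhood $N$ the extensions take values in the image of the chart. By the identity principle they represent $f^{n_j}$. Thus $f^{n_j}\to{\rm id}$ on $N$, and $T=0$ on $\pi^{-1}(N-\{y\})$. Finally, $T$ puts no mass on curves. ∎

## §2. The polar curve

From here until the proof of Theorem A, $\eta$ is a 2-form which satisfies (0.1) and has a pole. Blowing up periodic points of $E$, which does not change $Y$, we arrange that $E$ has simple normal crossings. The divisor of $\eta$ is invariant, so it is supported on $E$.

The surface $X$ is rational. Otherwise $K_X^{\otimes2}$ would have a nonzero holomorphic section. Its quotient by $\eta^2$ would be holomorphic on $X-E$, hence constant, and $\eta$ would have no pole. For related results on the shape of the polar curve, see [DJS].

**Lemma 2.1.** *Every meromorphic 2-form which is holomorphic off $E$ is a constant multiple of $\eta$. The space of polar parts of 2-forms along $E$ is one-dimensional. The poles of $\eta$ lie in a single connected component $D$ of $E$.*

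*Proof.* The quotient of such a form by $\eta$ is holomorphic on $X-E$, so it is constant. Since $H^1(X,K_X)=0$, every polar part comes from a global form. The space of polar parts is therefore a line. It is also a direct sum over the connected components of $E$. ∎

If $g=f^N$ fixes a curve $C$ pointwise, its multiplier normal to $C$ is a constant $t$. If $\eta$ has a pole of order $a+1$ on $C$, comparison of leading terms gives
$$\delta^N=t^{-a}.\tag{2.1}$$

**Proposition 2.2.** *Some iterate $g=f^N$ fixes pointwise a component $C$ of the polar divisor, in such a way that one of the following holds:*

- (a) *all poles of $\eta$ are simple, and $t=1$;*
- (b) *$a\ge1$, and $D$ is a tree of rational curves.*

*Proof.* Suppose first that $\eta$ has a multiple pole. By Lemma 2.1, $H^0(K_X+E)=0$. Since $X$ is rational, $H^1({\cal O}_E)\cong H^2({\cal O}(-E))=0$. So $D$ is a tree of rational curves.

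Write ${\rm div}\,\eta+E=A-B$, with $A$ and $B$ effective and without common component. Then $B\neq0$, so
$$(K_X+E)\cdot B=A\cdot B-B^2>0.$$
Thus some component $C$ of $B$ has $(K_X+E)\cdot C>0$. By adjunction, $C$ contains at least three nodes of $E$. An iterate fixes these nodes, and hence fixes $C$ pointwise. This is case (b).

Now suppose that the polar divisor $P$ is reduced. Then $h^1({\cal O}_P)=h^0(K_X+P)=1$. The residue of $\eta$ on a rational component has at least two poles, so that component contains at least two nodes of $P$. It follows that $P$ is a cycle of rational curves or a smooth elliptic curve.

Let $P$ be a cycle of curves $C_i$, and pass to an iterate which preserves each $C_i$ and each node. Let $\alpha_i$ be the multiplier along $C_i$ at the node where it follows $C_{i-1}$. The multipliers normal to $C_i$ at its two nodes are $\alpha_{i-1}^{-1}$ and $\alpha_{i+1}$, and their ratio is $\alpha_i^{C_i\cdot C_i}$. Hence $\prod_j\alpha_j^{C_i\cdot C_j}=1$ for every $i$. The intersection matrix is nonsingular, so the $\alpha_j$ are roots of unity. A further iterate satisfies (a).

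Let $P=C$ be elliptic. An iterate acts on $C$ by a translation preserving the normal bundle. This bundle has nonzero degree, so the translation has finite order. Thus some iterate $g$ fixes $C$ pointwise, and $g^*\eta=\eta$ by (2.1). It remains to show that $t$ is a root of unity.

Suppose not. The objects $X,g,\eta,C$ and a point of $C$ are defined over a finitely generated field. By [T, Lemma 4.1], this field embeds in a local field ${\bf k}$ in which $|t|\ne1$. Inverting $g$ if necessary, we assume $|t|<1$.

The form $\eta$ defines a $g$-invariant measure on the compact manifold $X({\bf k})$. It is positive on nonempty open sets and finite outside any neighborhood of $C({\bf k})$. Let $\rho$ be the norm of the canonical section of ${\cal O}(C)$ for a continuous metric, and fix $|t|<c<1$. For small $r$ we have
$$g\{\rho\ge r\}\supset\{\rho\ge cr\}.$$
So $\{cr\le\rho<r\}$ has measure zero for all small $r$. This is impossible, because $C({\bf k})\ne\emptyset$. ∎

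We fix $g=f^N$ and $C$ as in Proposition 2.2. If $t$ is a root of unity, we increase $N$ so that $t=1$. By (2.1), this happens exactly when $\delta$ is a root of unity.

Let $y=\pi(D)$ and $R={\cal O}_{Y,y}$, with maximal ideal ${\mathfrak m}$ and completion $\hat R$. Let $I_k\subset R$ be the ideal of functions vanishing to order at least $k$ along $C$.

**Lemma 2.3.** *The map $g^*$ acts on $I_k/I_{k+1}$ as multiplication by $t^k$. The order of vanishing along any one component of $D$ defines the ${\mathfrak m}$-adic topology of $R$.*

*Proof.* The first assertion follows by taking leading terms along $C$. Let $\varphi\in{\mathfrak m}$ vanish to order $n_i$ along the component $C_i$. Since ${\rm div}(\varphi\circ\pi)\cdot C_j=0$, we have $|C_j^2|\,n_j\ge n_i$ whenever $C_i$ meets $C_j$. So the $n_i$ are all comparable. By the theorem on formal functions, $\varphi$ lies in a high power of ${\mathfrak m}$ when they are large. The converse is clear. ∎

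Let ${\cal D}$ be the finitely generated $R$-module of derivations of $R$. Its elements are holomorphic vector fields on a punctured neighborhood of $y$, meromorphic along $D$. Its completion $\hat{\cal D}$ is the module of derivations of $\hat R$. For $\varphi,\psi\in R$ and $\xi\in{\cal D}$ we define
$$d\varphi\wedge d\psi=\{\varphi,\psi\}\,\eta,\qquad d(\iota_\xi\eta)=({\rm div}\,\xi)\,\eta .$$
By normality, $\{\varphi,\psi\}$ and ${\rm div}\,\xi$ belong to $R$. Taking the Lie derivative of the first equation gives
$$\{\xi\varphi,\psi\}+\{\varphi,\xi\psi\}-\xi\{\varphi,\psi\}=({\rm div}\,\xi)\{\varphi,\psi\}.\tag{2.2}$$
By the Leibniz rule, $\{{\mathfrak m}^k,R\}$ and ${\rm div}({\mathfrak m}^k{\cal D})$ lie in ${\mathfrak m}^{k-1}$. So both operations, and the identity (2.2), extend to the completions. The ring $\hat R$ is a domain, because $R$ is normal.

## §3. Linearization at the polar curve

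In this section $\delta$ is not a root of unity. Thus $a\ge1$, and the numbers $t^k$ are distinct. By Lemma 2.3, $g^*$ is diagonalizable on each $R/I_k$, and
$$\hat R=\prod_{k\ge0}R_k,\qquad R_k=\{\varphi:g^*\varphi=t^k\varphi\},\qquad R_0={\bf C}.\tag{3.1}$$
This is a formal linearization. To prove convergence we need to know that $t$ is algebraic.

**Theorem 3.1.** *The number $\delta$ is a Galois conjugate of $\lambda$.*

*Proof.* Let ${\cal E}\in\hat{\cal D}$ act on $R_k$ as multiplication by $k$. By (2.1), $\{R_j,R_k\}\subset R_{j+k+a}$, so (2.2) gives ${\rm div}\,{\cal E}=-a$. Choose $\xi\in{\cal D}$ congruent to ${\cal E}$ modulo ${\mathfrak m}^2\hat{\cal D}$. Then ${\rm div}\,\xi$ is a unit, so $d(\iota_\xi\eta)$ has a nonzero polar part.

Consider the finite-dimensional space ${\cal P}=H^0(\Omega^1_X(kD)/\Omega^1_X)$ of polar parts of 1-forms. For large $k$ we have just shown that $d$ maps ${\cal P}$ onto the line of Lemma 2.1. Hence $\delta$ is an eigenvalue of $f^*$ on ${\cal P}$. There is an equivariant exact sequence
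$$H^0(X,\Omega^1_X(kD))\to{\cal P}\to H^1(X,\Omega^1_X).$$
If $\delta$ is an eigenvalue on the right-hand term, we are done.

Otherwise there is a global meromorphic 1-form $\beta\ne0$, holomorphic off $D$, with $f^*\beta=\delta\beta$. The meromorphic vector field $\zeta$ defined by $\iota_\zeta\eta=\beta$ is $f$-invariant and holomorphic off $E$. Any curve of zeros of $\zeta$ is periodic, so $\zeta$ has finitely many zeros in $X-E$. But an invariant vector field vanishes at every saddle point, and $X-E$ contains infinitely many of these. ∎

For $|t|\neq1$, the next result is closely related to a theorem of Favre and Ruggiero [FR].

**Theorem 3.2.** *The germ $(Y,y)$ is isomorphic to the germ of a weighted cone $M$ at its vertex, in such a way that $g$ becomes $z\mapsto t\cdot z$.*

*Proof.* By (3.1), the maximal ideal of $\hat R$ has generators $\hat z_i\in R_{w_i}$ with $w_i\ge1$. Fix $l>\max w_i$, and choose $z_i\in R$ congruent to $\hat z_i$ modulo ${\mathfrak m}^l$. These functions embed $(Y,y)$ in $({\bf C}^n,0)$, and $g$ is the restriction of a germ
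$$G(z)=(t^{w_1}z_1,\dots,t^{w_n}z_n)+O(|z|^l).$$
A resonance $t^{k\cdot w}=t^{w_i}$ forces $k\cdot w=w_i$, and hence $|k|<l$. So $G$ is formally linearizable.

By Theorem 3.1 and (2.1), $t$ is algebraic. Baker's theorem [Ba, Theorem 3.1] then gives constants $c,s>0$ such that $|t^{k\cdot w}-t^{w_i}|\ge c|k|^{-s}$ for $|k|\ge l$. When $|t|\ne1$ this estimate is elementary. A formally linearizable germ with diagonal linear part is holomorphically linearizable if its nonzero divisors satisfy such an estimate (see [Rü, Ra]).

In the linearizing coordinates, the ideal of $Y$ is invariant under $z\mapsto t\cdot z$. Since the $t^k$ are distinct, this ideal is generated by weighted homogeneous polynomials. ∎

*Proof of Theorem B, parts 2 and 3.* If $|\delta|=1$, then $|t|=1$, and the powers of $g$ are dense in a circle acting on a neighborhood of $y$. By Lemma 1.1, applied to the original surface, $D$ lies in a rotation domain of rank 1.

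If $|\delta|\ne1$, we may assume that $|t|<1$. The conjugacy of Theorem 3.2 extends, by its functional equation, to a biholomorphism from the basin of $y$ onto $M$. The complement of the basin is invariant and has finite volume. Since $f$ multiplies volumes by $|\delta|^2\neq1$, that volume is zero. ∎

## §4. Recurrence

We now suppose that $\delta$ is a root of unity. Then $g^*\eta=\eta$, and $g^*$ is unipotent on each $R/{\mathfrak m}^k$ by Lemma 2.3. We will surround $D$ by small neighborhoods across which very little volume passes.

**Lemma 4.1.** *Suppose that there are continuous functions $u_\epsilon:X\to[0,1]$, equal to 1 near $D$, whose supports shrink to $D$ as $\epsilon\to0$, and such that*
$$\int_X|u_\epsilon\circ g-u_\epsilon|\,d{\rm vol}\to0.\tag{4.1}$$
*Then almost every point is recurrent.*

*Proof.* It suffices to show that a measurable set $S$ with pairwise disjoint iterates is null. We may assume that $S$ avoids a neighborhood of $D$, so $u_\epsilon=0$ on $S$ for small $\epsilon$.

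For every neighborhood $O$ of $D$ we have $\sum_n{\rm vol}(g^nS-O)\le{\rm vol}(X-O)<\infty$. So $g^nx\to D$ for almost every $x\in S$. Along such an orbit $u_\epsilon$ goes from 0 to 1. Therefore
$${\rm vol}(S)\le\sum_{n\ge0}\int_{g^nS}|u_\epsilon\circ g-u_\epsilon|\,d{\rm vol}\le\int_X|u_\epsilon\circ g-u_\epsilon|\,d{\rm vol},$$
and the right side tends to zero. ∎

Fix a Lipschitz function $\sigma:[0,\infty)\to[0,1]$ which equals 1 on $[0,1]$ and 0 on $[2,\infty)$. Below, $K$ denotes constants independent of $\epsilon$.

**Lemma 4.2.** *In case (a) of Proposition 2.2, functions as in Lemma 4.1 exist.*

*Proof.* Choose generators $z_1,\dots,z_n$ of ${\mathfrak m}$ such that
$$z_i\circ g\equiv z_i+\sum_{j>i}c_{ij}z_j\pmod{{\mathfrak m}^2}.$$
Take real numbers $1<w_1<\dots<w_n<2$, and set $r=\max|z_i|^{1/w_i}$. For some $c>0$ we have $|z_i\circ g-z_i|\le Kr^{w_i+c}$, and hence $|r\circ g-r|\le Kr^{1+c}$.

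Let $u_\epsilon=\sigma(r/\epsilon)$. Then $|u_\epsilon\circ g-u_\epsilon|$ is at most $Kr^c$, and it vanishes outside $\{r\le3\epsilon\}$. The poles of $\eta$ are simple with normal crossings, so $r^c$ is integrable for ${\rm vol}$. This gives (4.1). ∎

For multiple poles this estimate is too weak, and we need a first integral. At a smooth point, a unipotent area-preserving germ is formally the time-one map of a Hamiltonian flow. We show that this classical fact holds at $y$.

**Lemma 4.3.** *In case (b) of Proposition 2.2, there is a nonzero $H\in{\mathfrak m}\hat R$ with $g^*H=H$.*

*Proof.* The logarithm $V=\log g^*$ is a nonzero derivation of $\hat R$. Modulo any power of ${\mathfrak m}$, both sides of $g^{*n}\{\varphi,\psi\}=\{g^{*n}\varphi,g^{*n}\psi\}$ are polynomials in $n$. Differentiating at $n=0$ and using (2.2), we get ${\rm div}\,V=0$.

Let $F$ be as in §1. For $k\ge1$, the complex
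$$0\to{\cal O}(-kF)\xrightarrow{d}\Omega^1(\log D)(-kF)\xrightarrow{d}\Omega^2(\log D)(-kF)\to0$$
is exact at each point of $D$. Indeed, if $\{v=0\}$ is a branch of $D$, the Lie derivative along $v\partial_v$ is invertible on each term, and contraction with $v\partial_v$ provides a homotopy. For large $k$ we have $R^1\pi_*{\cal O}(-kF)=0$. Thus the last arrow is surjective on germs of sections along $D$.

For each large $k$, choose $\xi_k\in{\cal D}$ congruent to $V$ modulo ${\mathfrak m}^l\hat{\cal D}$, where $l\ge k$ is large. Then ${\rm div}\,\xi_k\in{\mathfrak m}^{l-1}$, so $d(\iota_{\xi_k}\eta)$ is a section of $\Omega^2(\log D)(-kF)$. It therefore equals $d\gamma_k$ for a section $\gamma_k$ of $\Omega^1(\log D)(-kF)$.

Since $D$ is a negative definite tree of rational curves, the link of $y$ has first Betti number zero. So on a punctured neighborhood of $y$ we can write
$$\iota_{\xi_k}\eta-\gamma_k=dh_k .$$
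By normality $h_k\in R$, and we normalize $h_k(y)=0$.

The order of $d(h_k-h_{k'})$ along $C$ tends to infinity with $\min(k,k')$. By Lemma 2.3, $h_k$ converges to some $H\in{\mathfrak m}\hat R$. For $\varphi\in R$ we have
$$\{\varphi,h_k\}=\xi_k\varphi-\frac{d\varphi\wedge\gamma_k}{\eta},$$
so $\{\varphi,H\}=V\varphi$. This holds on $\hat R$ by continuity. Thus $H\ne0$ and $VH=\{H,H\}=0$. ∎

The series $H$ may diverge, so we work with its truncations.

**Lemma 4.4.** *In case (b) of Proposition 2.2, functions as in Lemma 4.1 exist.*

*Proof.* Let $r=|z|$ for a local embedding $z$ of $(Y,y)$, and let ${\rm vol}_0$ be a smooth volume form on $X$. Near $D$ the functions $r$ and $r\circ g$ are comparable, and ${\rm vol}\le Kr^{-b}\,{\rm vol}_0$ for some $b>0$.

By Lemma 2.3, $H$ has a finite order $n_i$ along each component $C_i$ of $D$. Let $k_0>\max n_i$, and consider all $h\in R$ with $h\equiv H$ modulo ${\mathfrak m}^{k_0}$. Viewed as sections of ${\cal O}(-\sum n_iC_i)$, the functions $h\circ\pi$ all have the same restriction to $D$, and it vanishes identically on no component. So their multiplicities at points of $D$ are bounded by a number $\mu$ independent of $h$. With $c=1/\mu$, each $|h|^{-c}$ is therefore ${\rm vol}_0$-integrable near $D$.

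Choose $A$ with $cA>b$, then $k>\max(k_0,A+b)$, and finally $h\in R$ with $h\equiv H$ modulo ${\mathfrak m}^k$. On a neighborhood of $D$ we have
$$|h\circ g-h|\le Kr^k,\qquad {\rm vol}_0\{|h|\le s\}\le Ks^c .$$
Set
$$u_\epsilon=\sigma(r/\epsilon)\,\sigma(|h|/\epsilon^A).$$
Then $|u_\epsilon\circ g-u_\epsilon|$ is at most
$$\big|\sigma(r\circ g/\epsilon)-\sigma(r/\epsilon)\big|\,\sigma(|h|/\epsilon^A)+K\epsilon^{-A}\,|h\circ g-h|\,\sigma(r\circ g/\epsilon).$$
The first term is supported in $\{\epsilon/K\le r\le K\epsilon,\ |h|\le2\epsilon^A\}$, so its integral is at most $K\epsilon^{cA-b}$. The second is supported in $\{r\le K\epsilon\}$, and its integral is at most $K\epsilon^{k-b-A}$. Both exponents are positive. ∎

*Proof of Theorem A.* We first reduce to $m=1$. The $m$-th roots of $\eta$ form an unramified cyclic cover of $X-E$. For a suitable root $\delta'$ of $\delta$, the map $f$ lifts to a connected component of this cover and multiplies its tautological 2-form by $\delta'$. Complete this component to a normal finite cover of $X$, and take its minimal resolution. We obtain a compact Kähler surface with an automorphism of positive entropy, which satisfies (0.1) for a 2-form. Almost-everywhere recurrence there implies the same on $X$.

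So let $m=1$. There are three cases.

- If $\eta$ has no pole, Poincaré's theorem applies.
- If $\eta$ has a pole and $\delta$ is not a root of unity, Theorem 3.2 gives arbitrarily small $g$-invariant neighborhoods of $D$. Poincaré's theorem applies to their complements.
- If $\eta$ has a pole and $\delta$ is a root of unity, we use Lemmas 4.1, 4.2 and 4.4.

Now return to the original surface, and let $U$ be a Fatou component. Choose a recurrent point $x\in U-E$, and a sequence $f^{n_j}$ converging on $U$ to a map $\phi$ with $\phi(x)=x$. Since $|\delta|=1$, the map $\phi$ preserves ${\rm vol}$ near $x$, so it is locally invertible there.

Passing to a subsequence, we may assume that $n_{j+1}-n_j\to\infty$. Any limit $\phi'$ of $f^{n_{j+1}-n_j}$ on $U$ satisfies $\phi'\circ\phi=\phi$ near $x$. Hence $\phi'={\rm id}$, and $U$ is a rotation domain. ∎

*Proof of Theorem B, part 1.* Suppose that a Fatou component meets $D$. By Theorem A and Proposition 1.3, $g^{n_j}\to{\rm id}$ near $y$ for some $n_j\to\infty$. A unipotent matrix with a bounded subsequence of powers is the identity. So $g^*$ is trivial on every $R/{\mathfrak m}^k$, and $g={\rm id}$. This contradicts $\lambda>1$. ∎

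## §5. Global linearization

In this section $f$ is any automorphism of positive entropy. We build the model from the Fourier components of holomorphic functions, in the spirit of [BBD] and [H].

By [CT], the non-Kähler locus of the nef and big class $\theta$ is its null locus $E$. So $\theta$ contains a Kähler current with analytic singularities exactly along $E$. This gives a Kähler form $\omega$ and a function $\psi\le0$, continuous off $E$ and with logarithmic poles on $E$, such that
$$dd^c\psi\ge\omega\quad\text{on }X-{\rm supp}\,T.\tag{5.1}$$
Put $Y^\circ=Y-\pi({\rm supp}\,T)$. The next lemma is essentially in [DS, Mo], and its proof is Sibony's argument [S].

**Lemma 5.1.** *Holomorphic maps from the unit disk to $Y^\circ$ are uniformly Lipschitz near 0, as maps to $Y$. In particular, $Y^\circ$ is Kobayashi hyperbolic.*

*Proof.* In a chart $z$ at each point of $\pi(E)$, replace $\psi$ by $\max(\psi,|z|^2-K)$ with $K$ large. We obtain a continuous function $\psi'$ on $Y$. In each of finitely many charts covering $Y$, the function $\psi'-c|z|^2$ is plurisubharmonic on $Y^\circ$, for some $c>0$.

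For $p\in Y^\circ$, let $\ell_p\le0$ be $\log|z-z(p)|$, cut off at a fixed radius. Then $\ell_p+K\psi'$ is plurisubharmonic on $Y^\circ$, with $K$ independent of $p$. If $h$ is a holomorphic disk with $h(0)=p$, the maximum principle applies to $(\ell_p+K\psi')(h(\zeta))-\log|\zeta|$. It gives $\ell_p(h(\zeta))\le\log|\zeta|+K'$, with $K'$ uniform. ∎

**Proposition 5.2.** *If $U$ is a rotation domain, then $U=\pi^{-1}W$ for a component $W$ of $Y^\circ$. The powers of some iterate of $f$ are dense in a real torus ${\bf T}\subset{\rm Aut}(W)$ of dimension $d\ge1$.*

*Proof.* By Proposition 1.3, $\pi(U)$ lies in a component $W$ of $Y^\circ$. By Lemma 5.1 the iterates are equicontinuous on $W$, so $f^{n_j}\to{\rm id}$ on all of $W$.

Since $W$ is hyperbolic, ${\rm Aut}(W)$ is a Lie group [K, §5.4]. The iterates of $f$ which preserve $W$ form an infinite cyclic subgroup which is not discrete. Its closure is therefore compact, and we let ${\bf T}$ be the identity component. By Lemma 1.1, the connected set $\pi^{-1}W$ lies in the Fatou set, so it equals $U$. ∎

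An iterate of $f$ has only finitely many fixed points in $Y$. Thus ${\bf T}$ has finitely many fixed points in $W$, and they include $W\cap\pi(E)$.

**Lemma 5.3.** *Holomorphic functions separate the points of $W$. If distinct points $p_j\in W$ converge in $Y$ to a point of $\partial W-\pi(E)$, then some $h\in{\cal O}(W)$ is unbounded on $\{p_j\}$.*

*Proof.* The complement of ${\rm supp}\,T$ is locally pseudoconvex [FS], and so is the complement of a curve. Hence $U$ is locally pseudoconvex in $X$. By [E] and Richberg smoothing, $U$ has a smooth exhaustion $\rho\ge2$ with $dd^c\rho\ge-K\omega$. The Kähler metric $(K+1)\omega+dd^c(\rho-\log\rho)$ is complete.

We may therefore use the following $L^2$ theorem [De, Théorème 5.1]. If $dd^c\varphi+{\rm Ric}\,\omega\ge\omega$, then every $\bar\partial$-closed $(0,1)$-form in $L^2(U,e^{-\varphi})$ equals $\bar\partial v$ for some $v\in L^2(U,e^{-\varphi})$.

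By (5.1), $\Phi=\rho+(K+1)\psi$ satisfies $dd^c\Phi\ge\omega$ on $U$. Let $\{p_j\}$ be either a pair of points or a sequence as in the statement. In the second case $\Phi(p_j)\to\infty$.

Choose cutoff functions $\chi_j$ with small, disjoint supports, equal to 1 near $\pi^{-1}(p_j)$. Put $\ell_j=4\chi_j\log|z-z(p_j)|$ if this fiber is a point, and $\ell_j=0$ otherwise. Use the weight
$$\varphi=K_1\Phi+\kappa(\Phi)+\sum_j\ell_j,$$
with $K_1$ large and $\kappa\ge0$ convex and rapidly increasing. Then the curvature condition holds, and $\sum j\,\bar\partial\chi_j$ lies in $L^2(e^{-\varphi})$. Moreover $e^{-\varphi}$ is not locally integrable at any point of the fibers $\pi^{-1}(p_j)$.

The solution $v$ of $\bar\partial v=\sum j\,\bar\partial\chi_j$ therefore vanishes on these fibers. So $h=\sum j\chi_j-v$ descends to a holomorphic function on $W$ with $h(p_j)=j$. ∎

For $k\in{\bf Z}^d$, let $A_k\subset{\cal O}(W)$ consist of the functions on which ${\bf T}$ acts by the character $k$. We call these *weight functions*, and we call $k$ a *weight* if $A_k\ne0$. By Fejér's theorem, $A=\bigoplus A_k$ is dense in ${\cal O}(W)$. So the weight functions separate points, and the weights generate the group ${\bf Z}^d$.

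Take $d$ weight functions with independent weights. Their logarithmic differentials, evaluated on the vector fields generating ${\bf T}$, form an invertible constant matrix. Hence these vector fields are generically independent over ${\bf C}$, and $d\le2$.

We will use the fact that an injective holomorphic map between normal surfaces is an open embedding.

**Proposition 5.4.** *If $d=2$, then $M={\rm Spec}\,A$ is an affine toric surface. The domain $W$ embeds equivariantly in $M$ and meets every one-dimensional orbit.*

*Proof.* Invariant meromorphic functions on $W$ are constant. Choose meromorphic functions $x_1,x_2$ of weights $(1,0)$ and $(0,1)$. Each weight function is then a multiple of a monomial in $x_1,x_2$.

For each irreducible curve $G$ in the divisor of $x_1$ or $x_2$, put $v_G=({\rm ord}_Gx_1,{\rm ord}_Gx_2)$. By normality, $k$ is a weight exactly when $\langle k,v_G\rangle\ge0$ for all $G$. Since the weights span ${\bf R}^2$, the closed convex cone generated by the $v_G$ contains no line.

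Some weight function is nonconstant on $G$. Its weight $k$ is nonzero and satisfies $\langle k,v_G\rangle=0$. So $v_G$ lies on an extremal ray of the cone, and the cone is generated by at most two of the $v_G$.

Thus $M$ is $({\bf C}^*)^2$, ${\bf C}\times{\bf C}^*$ or ${\bf C}^2/\Gamma$, and each one-dimensional orbit meets the image of some $G$. The natural map $W\to M$ is injective by Lemma 5.3. ∎

**Proposition 5.5.** *If $d=1$, then either $W$ is of type (III), or $M={\rm Spec}\,A$ is a weighted cone. In the second case $W$ embeds equivariantly in $M$ and meets every one-dimensional orbit.*

*Proof.* We first construct a quotient curve. Let $W^*$ be the complement of the fixed points, and let $w$ be a meromorphic function of weight 1. The field ${\cal M}$ of invariant meromorphic functions is larger than ${\bf C}$, since otherwise all weight functions would be monomials in $w$.

In a flow box around $x\in W^*$, the elements of ${\cal M}$ are meromorphic functions of a transverse coordinate $s$ with $s(x)=0$. The order in $s$, suitably normalized, is a discrete valuation $p(x)$ of ${\cal M}$. Let $\Sigma$ be the set of these valuations.

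Choose $u\in{\cal M}$ of least positive order $e$ at $x$, and change $s$ so that $u=s^e$. All orders are multiples of $e$. Subtracting Laurent polynomials in $u$, we see that every element of ${\cal M}$ is a meromorphic function of $u$ on the box. Hence the functions $u$ are charts on $\Sigma$. The elements of ${\cal M}$ are meromorphic in these charts and separate points. So $\Sigma$ is a Hausdorff Riemann surface, and $p:W^*\to\Sigma$ is holomorphic and onto.

Suppose that weights of both signs occur. Then every integer is a weight, and we choose nonzero $x_\pm\in A_{\pm1}$. Every weight function has the form $x_+^k\,(b\circ p)$ with $b$ meromorphic on $\Sigma$. Therefore $(p,x_+)$ is injective on $\{x_+x_-\ne0\}$, and it embeds this set in $\Sigma\times{\bf C}^*$. If $\Sigma$ were compact, then $x_+x_-$ would be a nonzero constant. Every $b$ would then be holomorphic, hence constant, contradicting Lemma 5.3. This is type (III).

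Otherwise we may assume that all weights are nonnegative. Let $G$ be a component of multiplicity $e_G$ of a fiber $p^{-1}(q)$. Some weight function $w^k(b\circ p)$ is nonconstant on $G$, and necessarily $k>0$. For every component $G'$ of the same fiber,
$$\frac{{\rm ord}_{G'}w}{e_{G'}}\ge-\frac{{\rm ord}_qb}{k}=\frac{{\rm ord}_Gw}{e_G}.$$
By symmetry, equality holds. So ${\rm div}\,w=p^*\Delta$ for a ${\bf Q}$-divisor $\Delta$ on $\Sigma$, which is locally finite because $p$ is open and onto. By normality,
$$A_k=w^k\,H^0(\Sigma,\lfloor k\Delta\rfloor)\qquad(k\in{\bf Z}).$$

If $\Sigma$ were open, $A_{-1}$ would be nonzero. So $\Sigma$ is compact. We have $\deg\Delta>0$, since otherwise $\dim A_k\le1$ for all $k$, and $A$ could not separate the points of a surface. By [Dz], $A$ is then a finitely generated normal graded ring, and the one-dimensional orbits of $M$ correspond to the points of $\Sigma$. The map $W\to M$ is injective, and it meets all these orbits because $p$ is onto. ∎

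It remains to find the shape of $W$ inside the toric surface or cone $M$. For a compact, ${\bf T}$-invariant set $L\subset W$, let $\hat L\subset M$ be its polynomial hull. It is defined by the inequalities $|h|\le\max_L|h|$ for weight functions $h$. To see this, apply these inequalities to the Fourier components of the powers of a polynomial.

Let $W^\sharp\supset W$ be the union of the interiors of all the $\hat L$. In the toric case it is logarithmically convex. In the cone case it is stable under $0<|\tau|\le1$. In both cases it is connected and pseudoconvex, and it meets each one-dimensional orbit in a connected set.

If $M$ has a fixed point, then $W^\sharp$ contains it. In the toric case, take any $L$ meeting the open orbit. In the cone case, take $L\subset W^*$ with $p(L)=\Sigma$.

**Proposition 5.6.** $W=W^\sharp$.

*Proof.* Suppose that $q\in W^\sharp$ is a boundary point of $W$ in $M$. Let $O\subset\hat L$ be a connected neighborhood of $q$. Since $A$ is dense in ${\cal O}(W)$, every holomorphic function on $W$ is bounded on $W\cap O$.

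Consider a sequence in $W\cap O$ which converges to a point of $O-W$. By Lemma 5.3, its cluster points in $Y$ lie in the finite set $\pi(E)-W$. After shrinking $O$, we may therefore assume that $W\cap O$ lies in a disjoint union of charts of $Y$ centered at these points.

Let $z$ be the chart map on $W\cap O$, and set $z=0$ on $O-W$. Then $z$ is continuous on $O$, so it is holomorphic by Radó's theorem. Thus $O-W=\{z=0\}$ is a proper analytic subset of $O$. Since $W^\sharp$ is connected, it follows that $W^\sharp-W$ is a proper analytic subset of $W^\sharp$.

This subset is ${\bf T}$-invariant. If it contained a curve, it would contain the whole intersection of $W^\sharp$ with a one-dimensional orbit. But $W$ meets every such orbit. So $q$ is an isolated point of $W^\sharp-W$.

Now $z$ defines an open embedding of a neighborhood of $q$ into $Y$, sending $q$ to a point $y'\notin W$. So $W$ contains a punctured neighborhood of $y'$. Since $T$ puts no mass on curves, $T=0$ near $\pi^{-1}(y')$. Then $y'\in Y^\circ$, and hence $y'\in W$, a contradiction. ∎

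*Proof of Theorem C.* The first assertions follow from Proposition 5.2, and the three types from Propositions 5.4–5.6. In cases (I) and (II), the ideal ${\cal I}|_W$ is ${\bf T}$-invariant and is trivial away from the fixed point of $M$. So it extends to a homogeneous ideal on $M$. The blowup of this ideal is a smooth surface with an action of $({\bf C}^*)^d$. It contains $U$ as an open subset, on which an iterate of $f$ acts as an element of ${\bf T}$. ∎
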